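\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\setlist[enumerate]{label=(\alph*)}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\del}{\partial}
\newcommand{\NCFin}{\mathbf{NCFin}}
\newcommand{\defn}[1]{\emph{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
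\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\title[The noncommutative Witt algebra]{Polynomial representations of the\\ noncommutative Witt algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fh_n$ be the Lie algebra of derivations of the free associative algebra on $n$ generators over a field of characteristic~$0$. We prove that every finitely generated polynomial representation of $\fh_n$ is noetherian, both for finite $n$ and for $n=\infty$. Equivalently, right modules over the associative operad form a locally noetherian category. Concretely, in any tensor power of the free algebra, every subspace that is closed under substitutions is finitely generated. This contains Kemer's solution of Specht's problem, Shchigolev's theorem on T-spaces, and the noetherianity theorem of Sam--Snowden--Tosteson for the Witt algebra. The proof uses none of these three results, and so it also gives a new and short proof of Kemer's theorem.
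\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Derivations of a free associative algebra are the noncommutative counterparts of polynomial vector fields, and they form a noncommutative counterpart of the Witt algebra. Sam, Snowden and Tosteson \cite{SST} proved that finitely generated polynomial representations of the Witt algebra are noetherian. In this paper we prove the same statement in the noncommutative setting, where it is much stronger. Already for the standard representation it implies that every associative algebra in characteristic~$0$ has a finite basis of polynomial identities. We first state the results and describe the proof, and then discuss how they fit with earlier work.

\subsection{Definitions}

Throughout, $\bk$ is a field of characteristic~$0$. Let $\bV_n=\bk\langle x_1, \ldots, x_n \rangle$ be the free associative algebra and let $\fh_n$ be its Lie algebra of derivations, which we call the \defn{noncommutative Witt algebra}. Put $\bV=\bV_{\infty}=\bigcup_n \bV_n$ and $\fh_{\infty}=\bigcup_n \fh_n$. Following \cite{SST}, we call a representation of $\fh_n$ \defn{polynomial} when it is a subquotient of a direct sum of the representations $\bV_n^{\otimes d}$.

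Let $\bV_+$ be the augmentation ideal of $\bV$. A \defn{T-space} in $\bV^{\otimes d}$ is a subspace preserved by $\phi^{\otimes d}$ for every algebra endomorphism $\phi$ of $\bV$ with $\phi(\bV_+) \subset \bV_+$. It is \defn{finitely generated} if it is the smallest T-space containing some finite set. A \defn{T-ideal} is an ideal of $\bV$ that is also a T-space.

\begin{example}
The polynomial identities of $m \times m$ matrices form a subrepresentation of $\bV_n$. For $n \ge 2$ these subrepresentations decrease strictly with $m$. Thus $\bV_n$ itself has infinite length.
\end{example}

\begin{example}
The space of cyclic words $\bV_n/[\bV_n,\bV_n]$ is a polynomial representation. So are the spaces of noncommutative differential forms, and the lower central series quotients studied in \cite{FS}. Every polynomial representation of the usual Witt algebra pulls back to a polynomial representation of $\fh_n$.
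\end{example}

\subsection{Main results}

Our first theorem is the noncommutative form of \cite[Theorem~1.3]{SST}.

\begin{theorem} \label{mainthm1}
Let $1 \le n \le \infty$. Every subrepresentation of a finitely generated polynomial representation of $\fh_n$ is finitely generated.
\end{theorem}

We deduce it from the following elementary statement.

\begin{theorem} \label{mainthm2}
For every $d \ge 0$, every T-space in $\bV^{\otimes d}$ is finitely generated.
\end{theorem}

For T-ideals in $\bV$ this is Kemer's theorem \cite{Kemer87}, and for $d=1$ it is Shchigolev's theorem \cite{Shchigolev}. To our knowledge it is new for every $d \ge 2$. The hypothesis on the characteristic cannot be dropped, even for T-ideals \cite{Belov}.

There is also a combinatorial formulation. Let $\NCFin$ be the category of finite sets in which a morphism is a function together with a total order on each of its fibers. A functor from $\NCFin^{\op}$ to vector spaces is the same thing as a right module over the unital associative operad.

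\begin{theorem} \label{mainthm3}
The category of $\NCFin^{\op}$-modules over $\bk$ is locally noetherian. So is the category of right modules over any quotient of the unital or the non-unital associative operad.
\end{theorem}

\begin{remark}
The second main theorem of \cite{SST}, the rationality of Hilbert series, does not carry over. For $2 \le n<\infty$ the number of cyclic words of length $j$ is asymptotic to $n^j/j$, so the Hilbert series of $\bV_n/[\bV_n,\bV_n]$ is not rational.
\end{remark}

\subsection{Overview of proof}

A T-space $N$ is not closed under any multiplication, and this is the basic difficulty. However, the elements of $N$ that are linear in one marked variable $y$ are closed under $y \mapsto ayb$. They form a bimodule $\del N$, the \defn{derivative} of $N$, from which $N$ can be recovered in positive degrees by Euler's formula. In \S \ref{s:deriv} we turn this into a criterion for noetherianity. We then apply the criterion twice.

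The first application is to algebras with a polynomial identity.

\begin{theorem} \label{mainthm4}
If $I$ is a non-zero T-ideal then the T-spaces in $(\bV/I)^{\otimes d}$ satisfy the ascending chain condition.
\end{theorem}

Classical results reduce this to tensor powers of an algebra of generic matrices. We then enlarge the problem, and treat \emph{all} finite modules over rings of matrix invariants that carry an action of substitutions. This permits noetherian induction on the support. In the inductive step, central polynomials act on the marked variable as an ideal in a ring of invariants. The Hilbert basis theorem and the Artin--Rees lemma then reduce us to modules with smaller support.

The second application removes the identity. We show that a module over the free algebra, with an action of substitutions, is free as soon as it has no torsion. This gives a Hilbert basis theorem and an Artin--Rees lemma for the free algebra. Differentiating turns one tensor factor $\bV$ into a free bimodule, and Theorem~\ref{mainthm2} follows by induction on the number of free factors.

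\subsection{Some consequences}

The following statements are immediate from the main theorems.
\begin{itemize}
\item Let $A$ be an associative algebra and let $S \subset A^{\otimes d}$ be any subspace. The elements of $\bV_+^{\otimes d}$ all of whose values on $A$ lie in $S$ follow, by substitutions and linear combinations alone, from finitely many of them. For $S=0$ these are the tensor identities of $A$, which are studied for matrices in \cite{HP}.
\item For each $d$, every T-space of trace polynomials having at most $d$ traces in each term is finitely generated.
\item Every relatively free algebra $\bV_+/I$ has a resolution whose terms are finite direct sums of the projective modules $\bV_+^{\otimes d}$. The first step of the resolution is Kemer's theorem. The later steps say that there are finitely many relations among the basic identities, finitely many relations among those, and so on.
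\end{itemize}

\subsection{Motivation}

The operadic Schur--Weyl duality of \cite{SST} attaches a category of polynomial representations to every operad. For the commutative operad, noetherianity of this category is deduced there from the Gr\"obner theory of \cite{SS}. The associative operad is among the examples listed in \cite[\S 2.5]{SST}, but no finiteness theorem is obtained for it. Its wiring category $\NCFin$ also arises in the study of configuration spaces \cite{EW}.

A second motivation comes from ring theory. The identities of an algebra over an operad form a submodule of the standard representation, so local noetherianity is a strong form of Specht's property. For associative algebras the strong form turns out to be easier to prove directly, because it is a statement about a class of modules that is closed under derivatives and tensor products.

\subsection{Open problems}

\begin{enumerate}
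\item Is the category of right modules over the Lie operad locally noetherian? This would settle Specht's problem for Lie algebras in characteristic~$0$; see \cite{Drensky}.
\item The adjoint representation of $\fh_n$ is not polynomial. Are its tensor powers noetherian for finite $n$? Do subalgebras of finite codimension in $\fh_n$ have finite dimensional homology in each degree?
\item What is the Krull--Gabriel dimension of $\bV^{\otimes d}$?
\end{enumerate}

\subsection{Relation to other work}

Kemer's proof goes through the representability of relatively free algebras and the theory of Kemer polynomials; see \cite{AGPR} for a full account and \cite{AK} for graded algebras. We use neither, and we do not reprove representability. We do borrow two ideas from that theory. One is the absorption of traces by alternating polynomials, which goes back to Razmyslov. The other is Kemer's passage from infinitely many variables to finitely many even and odd variables. The use of T-spaces in finite basis problems is due to Grishin \cite{Grishin}. For an operadic treatment of Specht's problem in another variety, see \cite{DIU}.

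Feigin, Kanel-Belov and Khoroshkin \cite{FKK} extended the theorem of \cite{SST} to tensor products of modules of tensor fields. They find an ideal of multiplication operators inside the enveloping algebra and then apply the Artin--Rees lemma. Our Proposition~\ref{prop:conductor} follows the same pattern.

Induction by means of a derivative functor is familiar in representation stability \cite{CEFN, GL}, as is the use of boundedness to reduce to finitely many variables \cite{Snowden}. The proof of Proposition~\ref{prop:free} is adapted from Beidar's argument in the theory of functional identities \cite{Beidar, BCM}.

\subsection{Outline}

In \S \ref{s:bg} we fix our language and state the results that we quote. In \S \ref{s:deriv} we study the derivative. Theorem~\ref{mainthm4} is proved in \S \ref{s:pi}, and Theorems~\ref{mainthm1}, \ref{mainthm2} and~\ref{mainthm3} are proved in \S \ref{s:free}.

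\section{Background} \label{s:bg}

In this section, we set up the category in which we work and recall some classical theorems.

\subsection{Modules} \label{ss:modules}

Let $\Gamma$ be either the trivial group or $\bZ/2$. The main theorems concern the first case, but \S \ref{s:pi} requires the second. The letters $U$ and $V$ denote finite dimensional $\Gamma$-graded vector spaces. A \defn{variable} is a member of a homogeneous basis. We write $\rT(U)$ for the tensor algebra and $\rT_+(U)$ for its augmentation ideal. We refer to the $\Gamma$-grading as \defn{parity}, and reserve \defn{degree} for word length. Except in \S \ref{ss:hook}, no signs are attached to parity.

A \defn{substitution} from $U$ to $U'$ is a parity-preserving algebra homomorphism $\rT(U) \to \rT(U')$ that sends $U$ into $\rT_+(U')$. Let $\cC$ be the category whose objects are the spaces $U$ and whose morphisms are the substitutions. Let $F$ and $F_+$ be the functors $U \mapsto \rT(U)$ and $U \mapsto \rT_+(U)$.

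A \defn{module} is a functor from $\cC$ to vector spaces that is a subquotient of a direct sum of tensor powers of $F$, where tensor products are pointwise. We write $\phi(m)$ for the action of a substitution $\phi$. The following properties are clear for $F^{\otimes d}$ and pass to every module $M$.
\begin{itemize}
\item The restriction of $M$ to linear maps is a polynomial functor. In particular, $M$ is graded by degree, and $M=M(0) \oplus M_+$, where $M_+$ is the part of positive degree.
\item The space $M(U)$ is the part of $M(U \oplus U')$ of degree $0$ in the variables of $U'$. We call these \defn{new} variables.
\item The part $M_{\ge j}$ of degree at least $j$ is a submodule, and a substitution acts on $M_{\ge j}/M_{\ge j+1}$ through its linear part.
\item If $\phi$ varies in a finite dimensional affine space of substitutions then $\phi(m)$ depends polynomially on $\phi$.
\end{itemize}

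When $\Gamma$ is trivial, modules are the polynomial $\cC$-modules of \cite[\S 3.1]{SST} for the non-unital associative operad. Taking the union over $U=\bk^n$ identifies submodules of $F^{\otimes d}$ with T-spaces in $\bV^{\otimes d}$.

\subsection{Algebras}

An \defn{algebra} is a module $\cR$ with a natural associative unital multiplication. An \defn{$\cR$-module} is a module with a natural action of $\cR$. Ideals and $\cR$-submodules are always required to be subfunctors. For example, when $\Gamma$ is trivial the ideals of $F$ are the T-ideals.

An $\cR$-module is \defn{finitely generated} if finitely many elements generate it under $\cR$ and substitutions together. It is \defn{noetherian over $\cR$} if its $\cR$-submodules satisfy the ascending chain condition, or equivalently, are all finitely generated. This property passes to subquotients and extensions. When $\cR=\bk$ we simply say \defn{noetherian}.

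\subsection{Bounded modules}

As a polynomial functor, a module $M$ is a direct sum of functors $U \mapsto \bigotimes_{\gamma \in \Gamma} \bS_{\lambda_{\gamma}}(U_{\gamma})$, where $\bS_{\lambda}$ is the Schur functor. We call $M$ \defn{bounded} if there is an $h$ such that all the partitions occurring have at most $h$ rows. We then say that $V$ is \defn{large} for $M$ if $\dim V_{\gamma} \ge h$ for all $\gamma$. A subquotient of $M$ that vanishes on a large $V$ is zero. Tensor products of bounded modules are bounded, by the Littlewood--Richardson rule.

\begin{definition}
An algebra $D$ is \defn{affine} if it is commutative and bounded, $D(0)=\bk$, and each $D(U)$ is a finitely generated $\bk$-algebra. A $D$-module $Y$ is \defn{finite} if it is bounded and each $Y(U)$ is a finitely generated $D(U)$-module.
\end{definition}

\begin{lemma} \label{lem:finite}
Let $Y$ be a finite module over an affine algebra $D$. Then $Y$ is noetherian over $D$, and its $D$-module subquotients are finite. Moreover, there is an integer $g$ such that every $Y(U)$ is generated over $D(U)$ in degrees $\le g$.
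\end{lemma}

\begin{proof}
Each $Y(U)$ is a noetherian $D(U)$-module, so subquotients are finite. Let $V$ be large for $Y$. A chain of $D$-submodules stabilizes on $V$, and hence stabilizes. The module $Y/D_+Y$ is finite dimensional on $V$, and hence vanishes in high degrees.
\end{proof}

\subsection{Generic matrices} \label{ss:generic}

Let $n \ge 1$. An element of $\rT(U)$ defines a polynomial map $\Hom(U, \Mat_n) \to \Mat_n$; parity plays no role here. Let $R_n(U)$ be the resulting algebra of maps. Thus $R_n=F/I_n$, where $I_n$ is the ideal of identities of $\Mat_n$. Let $C_n(U)$ be the algebra generated by the traces of elements of $R_n(U)$, and put $\overline{R}_n=C_nR_n$. Both $C_n$ and $\overline{R}_n$ are modules, as they are quotients of $\Sym(F_+)$ and $\Sym(F_+) \otimes F$.

By \cite{Procesi}, $C_n(U)$ is the ring of $\GL_n$-invariant functions on $\Hom(U, \Mat_n)$, and $\overline{R}_n(U)$ is the module of equivariant maps to $\Mat_n$. Hilbert's finiteness theorem and the Cauchy formula then show that $C_n$ is affine and that $\overline{R}_n$ is a finite $C_n$-module. Since $\GL_n$ is reductive, every homomorphism from $C_n(U)$ to an algebraically closed field $K$ is given by the traces of a representation $\rT(U) \to \Mat_n(K)$.

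We will use Razmyslov's central polynomial \cite{Razmyslov73}, \cite[\S 1.4]{Rowen}. This is a multilinear polynomial $f_n(x_1, \ldots, x_{n^2}, z_1, z_2, \ldots)$, alternating in the $x_i$, whose values on $\Mat_n$ are scalar and not all zero. Let $\fc_n(U) \subset R_n(U)$ be the span of its values on $\rT_+(U)$.

\begin{lemma} \label{lem:central}
The submodule $\fc_n$ is central in $R_n$. It is an ideal of $C_n$ contained in $(C_n)_+$.
\end{lemma}

\begin{proof}
A value of $f_n$ is a scalar matrix, so it equals $\frac{1}{n}$ times its trace. Left multiplication by $a$ has trace $n \tr(a)$ on the $n^2$-dimensional space $\Mat_n$. As $f_n$ is alternating, we get
\[
n \tr(a) f_n(x_1, \ldots, x_{n^2}, z) = \sum_{i} f_n(x_1, \ldots, ax_i, \ldots, x_{n^2}, z).
\]
Thus $\fc_n$ is closed under multiplication by traces.
\end{proof}

\subsection{Polynomial identities}

We need three further results on PI algebras, that is, algebras that satisfy a non-zero polynomial identity. All three predate the solution of Specht's problem.

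\begin{theorem} \label{thm:classical}
We have the following:
\begin{enumerate}
\item Let $\Gamma$ be trivial and let $I \subset F$ be a non-zero ideal. There is an $h$ such that $\lambda_{h+1} \le h$ for every $\bS_{\lambda}$ occurring in $F/I$.
\item A $\bZ/2$-graded $\bk$-algebra whose even part is PI is itself PI.
\item A finitely generated PI $\bk$-algebra satisfies all the identities of $\Mat_n$, for some $n$.
\end{enumerate}
\end{theorem}

Statement (a) is the hook theorem of Amitsur--Regev \cite{AR}, and (b) is a case of a theorem of Bergen--Cohen \cite{BC}. Statement (c) is a standard form of the Razmyslov--Kemer--Braun theorem \cite{Razmyslov74, Kemer80, Braun}. That theorem says that the Jacobson radical is nilpotent. The quotient by the radical satisfies the identities of a matrix algebra, and $I_{a+b} \subset I_aI_b$ by Lewin's theorem \cite{Lewin}.

\section{The derivative} \label{s:deriv}

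In this section, we introduce the derivative and prove the criteria for noetherianity used in the rest of the paper. The group $\Gamma$ may be trivial or $\bZ/2$.

\subsection{Definitions}

For $\gamma \in \Gamma$, let $y_{\gamma}$ be a new variable of parity $\gamma$, called a \defn{marker}. For a module $M$, let $\del_{\gamma} M(U)$ be the part of $M(U \oplus \bk y_{\gamma})$ of degree one in $y_{\gamma}$. A substitution of $U$ acts on it by fixing the marker. The \defn{derivative} of $M$ is $\del M=\bigoplus_{\gamma} \del_{\gamma} M$. The functor $\del$ is exact and commutes with direct sums, and
\begin{equation} \label{eq:leibniz}
\del F = \bigoplus_{\gamma} F y_{\gamma} F, \qquad \del(L \otimes Y) = (\del L \otimes Y) \oplus (L \otimes \del Y).
\end{equation}
Hence $\del M$ is again a module. If $M$ is an $\cR$-module then so is $\del M$, through the inclusion $\cR(U) \subset \cR(U \oplus \bk y_{\gamma})$.

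Let $p \in \del_{\gamma} M(U)$. If we substitute for the marker and fix $U$, the image of $p$ depends linearly on the image of the marker. This gives two constructions. Put $E=F \otimes F^{\op}$, and let $a$, $b$ and $w$ be homogeneous for parity.
\begin{itemize}
\item For $a,b \in \rT(U)$, let $p \cdot (a \otimes b)$ be the image of $p$ under $y_{\gamma} \mapsto a y_{\gamma'} b$, where $\gamma'$ is chosen so that parity is preserved. This makes $\del M$ a right $E$-module.
\item For $w \in \rT_+(U)$, let $\epsilon_M(p \otimes w)$ be the image of $p$ under $y_{\gamma} \mapsto w$ if $w$ has parity $\gamma$, and $0$ otherwise. This defines a map of modules
\[
\epsilon_M \colon \del M \otimes_E F_+ \to M.
\]
\end{itemize}
Both constructions are natural in $M$. The second decomposition in \eqref{eq:leibniz} is one of $E$-modules, and $\epsilon_{L \otimes Y}$ is given by $\epsilon_L$ on the first summand and by $\epsilon_Y$ on the second.

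Let $x_1, \ldots, x_r$ be the variables of $U$ and let $u \in M(U)$. Let $\del_i u \in \del M(U)$ be the part linear in the marker $y$ of the image of $u$ under $x_i \mapsto x_i+y$. If $u$ has degree $j$ then we have Euler's formula
\begin{equation} \label{eq:euler}
j u = \sum_{i=1}^r \epsilon_M(\del_i u \otimes x_i).
\end{equation}

\begin{lemma} \label{lem:delfinite}
If $Y$ is a finite module over an affine algebra $D$ then so is $\del Y$.
\end{lemma}

\begin{proof}
The branching rule shows that $\del Y$ is bounded. Grade $D(U \oplus \bk y_{\gamma})$ and $Y(U \oplus \bk y_{\gamma})$ by the degree in $y_{\gamma}$. We obtain a finitely generated graded module over a finitely generated graded algebra. Each of its graded pieces is finitely generated over the degree $0$ part $D(U)$.
\end{proof}

\subsection{A criterion for noetherianity}

The following proposition lets us differentiate just one factor of a tensor product, provided the other factor is insensitive to some ideal of $F$.

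\begin{proposition} \label{prop:key}
Let $L$ be a module with $L(0)=0$, let $Y$ be a module over an algebra $\cR$, and let $I \subset F_+$ be an ideal of $F$ with $\epsilon_Y(\del Y \otimes I)=0$. Suppose that:
\begin{enumerate}
\item $\del L \otimes Y$ is noetherian over $E \otimes \cR$;
\item for every $(E \otimes \cR)$-submodule $P$ of $\del L \otimes Y$, the module $P \otimes_E (F_+/I)$ is noetherian over $\cR$.
\end{enumerate}
Then $L \otimes Y$ is noetherian over $\cR$.
\end{proposition}

\begin{proof}
Write $\epsilon \colon (\del L \otimes Y) \otimes_E F_+ \to L \otimes Y$ for the $\cR$-linear map induced by $\epsilon_L$. For an $\cR$-submodule $N \subset L \otimes Y$, let $\delta N$ be the projection of $\del N$ to $\del L \otimes Y$. This is an $(E \otimes \cR)$-submodule. Define an $\cR$-submodule of $L \otimes Y$ by
\[
\sigma N = N + \epsilon(\delta N \otimes F_+).
\]
Both $\delta$ and $\sigma$ preserve inclusions and directed unions.

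By the assumption on $I$, we have $\epsilon(\delta N \otimes I)=\epsilon_{L \otimes Y}(\del N \otimes I) \subset N$. Thus $\sigma N/N$ is a quotient of $\delta N \otimes_E (F_+/I)$, and so it is noetherian over $\cR$ by (b). It follows that $\sigma^j N/N$ is noetherian over $\cR$ for all $j$.

Put $N^{\infty}=\bigcup_j \sigma^j N$, so that $\sigma N^{\infty}=N^{\infty}$. Let $\theta$ be the operator on $L(U) \otimes Y(U)$ that multiplies by the degree of the first factor. By \eqref{eq:euler} for $L$,
\[
\theta N^{\infty} \subset \epsilon(\delta N^{\infty} \otimes F_+) \subset N^{\infty}.
\]
The operator $\theta$ is diagonalizable, and its eigenvalues are positive integers. It is therefore bijective on every subspace that it preserves. Hence
\begin{equation} \label{eq:recover}
N^{\infty}=\epsilon(\delta N^{\infty} \otimes F_+).
\end{equation}

Now let $N_1 \subset N_2 \subset \cdots$ be a chain of $\cR$-submodules with union $N$. Then $\delta N^{\infty}$ is the directed union of the $\delta \sigma^j N_i$. By (a), it equals $\delta \sigma^j N_i$ for some $i$ and $j$. By \eqref{eq:recover} we get $N \subset N^{\infty} \subset \sigma^{j+1} N_i$. Since $\sigma^{j+1} N_i/N_i$ is noetherian over $\cR$, the chain stabilizes.
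\end{proof}

\subsection{Stable noetherianity}

A module is \defn{static} if every substitution acts on it through its linear part. Static algebras will appear as associated graded rings, and we build them into our inductive hypothesis.

\begin{definition}
An $\cR$-module $M$ is \defn{stably noetherian over $\cR$} if $M \otimes A$ is noetherian over $\cR \otimes A$ for every static affine algebra $A$. When $\cR=\bk$ we say \defn{stably noetherian}.
\end{definition}

This property passes to subquotients and extensions. Taking $A=\bk$ shows that it implies noetherianity over $\cR$.

\begin{corollary} \label{cor:key}
Let $M$ be a module with $\dim M(0)<\infty$. If $\del M$ is stably noetherian over $E$ then $M$ is stably noetherian.
\end{corollary}

\begin{proof}
Let $A$ be static and affine. The module $M(0) \otimes A$ is noetherian over $A$ by Lemma~\ref{lem:finite}. For the other summand of $M \otimes A$, we apply Proposition~\ref{prop:key} with $L=M_+$, $Y=\cR=A$ and $I=F_+^2$. We have $\epsilon_A(\del A \otimes I)=0$ because $A$ is static, and (a) holds by assumption.

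To check (b), put $W=F_+/F_+^2$ and let $A'=\bk \oplus W$ with $W^2=0$. This is a static affine algebra. The module $P \otimes_E W=(P/PE_+) \otimes W$ is a subquotient of $\del M \otimes A \otimes A'$, so it is noetherian over $E \otimes A \otimes A'$. Since $E_+$ and $W$ act on it by zero, it is noetherian over $A$.
\end{proof}

The next two propositions are versions of the Hilbert basis theorem and the Artin--Rees lemma.

\begin{proposition} \label{prop:hilbert}
Let $M$ be a module over an affine algebra $D$. If $M/D_+M$ is stably noetherian then $M$ is stably noetherian over $D$.
\end{proposition}

\begin{proof}
The algebra $\gr D=\bigoplus_j D_{\ge j}/D_{\ge j+1}$ is static and affine. Let $A$ be static and affine, and filter $M \otimes A$ by the submodules $D_{\ge j}M \otimes A$. The associated graded module is a quotient of $(M/D_+M) \otimes \gr D \otimes A$, so it is noetherian over $\gr D \otimes A$. The filtration is finite in each degree. Hence two nested $(D \otimes A)$-submodules of $M \otimes A$ with the same associated graded module are equal, and the result follows.
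\end{proof}

\begin{proposition} \label{prop:conductor}
Let $M$ be a module over an affine algebra $D$, and let $\fc \subset D_+$ be an ideal. If $M/\fc^j M$ is stably noetherian for all $j$ then $M$ is stably noetherian over the subalgebra $\bk \oplus \fc$.
\end{proposition}

\begin{proof}
The Rees algebra $D'=\bigoplus_{j \ge 0} \fc^j$ is affine. Let $M'=\bigoplus_{j \ge 0} \fc^j M$. Then $M'/D'_+M'=M/D_+M$ is a quotient of $M/\fc M$. By Proposition~\ref{prop:hilbert}, $M$ is stably noetherian over $D$ and $M'$ is stably noetherian over $D'$.

Let $A$ be static and affine. Let $N_1 \subset N_2 \subset \cdots$ be submodules of $M \otimes A$ that are stable under $\fc$ and $A$. The chain $DN_i$ stabilizes, say at $P=DN_s$. Since $\fc$ is an ideal of $D$, we have $\fc P=\fc N_s \subset N_s$.

The $(D' \otimes A)$-submodule $\bigoplus_j \big(P \cap (\fc^j M \otimes A)\big)$ of $M' \otimes A$ is generated by finitely many of its summands. Thus for large $j$ we have
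\[
P \cap (\fc^j M \otimes A) \subset \fc P \subset N_s.
\]
Fix such a $j$. Then $N_i \cap (\fc^j M \otimes A)$ is independent of $i \ge s$. The images of the $N_i$ in $(M/\fc^j M) \otimes A$ stabilize by assumption, and so the $N_i$ stabilize.
\end{proof}

\subsection{An example}

These tools already handle the usual Witt algebra. Let $\Gamma$ be trivial and let $S$ be the affine algebra $U \mapsto \Sym(U)$. Then $\del S \cong S$. So $\del(S^{\otimes d})$ is a sum of $d$ copies of $S \otimes S^{\otimes (d-1)}$, with $E$ acting through the first factor. Suppose that $S^{\otimes (d-1)}$ is stably noetherian. Then $\del(S^{\otimes d})$ is stably noetherian over $E$ by Proposition~\ref{prop:hilbert}, and $S^{\otimes d}$ is stably noetherian by Corollary~\ref{cor:key}. By induction every $S^{\otimes d}$ is noetherian. This proves \cite[Theorem~1.3]{SST} without the Gr\"obner theory of \cite{SS}.

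\section{Algebras with a polynomial identity} \label{s:pi}

In this section, we prove Theorem~\ref{mainthm4}. Until \S \ref{ss:hook} we take $\Gamma=\bZ/2$.

\subsection{Statement of results}

Fix $n,d \ge 1$. Most of the work goes into the following theorem.

\begin{theorem} \label{thm:trace}
Every finite $C_n^{\otimes d}$-module is stably noetherian.
\end{theorem}

The theorem concerns all submodules, not only those stable under $C_n^{\otimes d}$. Since $R_n^{\otimes d}$ is a submodule of the finite module $\overline{R}_n^{\otimes d}$, we obtain:

\begin{corollary} \label{cor:generic}
The module $R_n^{\otimes d}$ is noetherian.
\end{corollary}

\subsection{Prime ideals}

We first check that minimal primes are compatible with substitutions.

\begin{lemma} \label{lem:primes}
Let $B$ be a non-zero algebra that is a finite module over an affine algebra acting centrally, and let $V$ be large for $B$. There are ideals $\fP_1, \ldots, \fP_r$ of $B$ such that $\fP_1 \cdots \fP_r=0$ and each $\fP_i(V)$ is a prime ideal of $B(V)$.
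\end{lemma}

\begin{proof}
The ring $B(V)$ is noetherian, so some product of its minimal primes is zero. Since $V$ is large, it is enough to show that each minimal prime $\fp$ equals $\fP(V)$ for an ideal $\fP$ of $B$. Define
\[
\fP(U) = \{ b \in B(U) \mid \phi(b) \in \fp \text{ for all substitutions $\phi$ from $U$ to $V$} \}.
\]
This is an ideal of $B$ with $\fP(V) \subset \fp$. By minimality, it suffices to show that $\fP(V)$ is prime.

Let $b,b' \in B(V)$ lie outside $\fP(V)$. Choose substitutions that carry $b$ and $b'$, respectively, out of $\fp$. Let $\phi$ be a general point of the affine space spanned by these two and the identity. Then $\phi(b), \phi(b') \notin \fp$, and $\phi$ has invertible linear part. Choose $c$ with $\phi(b)c\phi(b') \notin \fp$. Some homogeneous component of this element, say of degree $j$, lies outside $\fp$. Now $\phi$ acts invertibly on $B(V)/B(V)_{\ge j+1}$, so $c \equiv \phi(c')$ in this quotient for some $c'$. Then the degree $j$ component of $\phi(bc'b')$ lies outside $\fp$. Minimal primes of a $\bZ$-graded ring are homogeneous, so $\phi(bc'b') \notin \fp$. Thus $bc'b' \notin \fP(V)$.
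\end{proof}

\subsection{Derivatives of traces} \label{ss:traces}

Let $C$ be a quotient algebra of $C_n^{\otimes d}$ such that every $C(U)$ is a domain. Let $\tau_1, \ldots, \tau_d \colon F_+ \to C$ be the trace maps of the $d$ tensor factors. Their images generate $C$. By cyclicity of the trace, $\del C(U)$ is spanned over $C(U)$ by the elements $\tau_i(wy)$, where $y$ is a marker and $w \in \rT(U)$ is a word.

We let $F$ act on derivatives through the second factor of $E$, that is, by $y \mapsto ya$. This is a left action, and it commutes with the action of $C$. Let $\fa$ be the largest submodule of $C \otimes F$ that annihilates $\del C$. It is an ideal, and we put $B=(C \otimes F)/\fa$.

\begin{lemma} \label{lem:B}
We have the following:
\begin{enumerate}
\item $B$ is a finite $C$-module.
\item Some non-zero element of $C$ maps into the ideal of $B$ generated by $F_+$.
\end{enumerate}
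\end{lemma}

\begin{proof}
(a) Consider the finitely many elements $\tau_i(y)$ and $\tau_i(zy)$, where the marker $y$ and the new variable $z$ have either parity. Substitutions for $z$ produce a spanning set of $\del C$ over $C$, and they can be made independently of substitutions on $U$. Hence $b \in (C \otimes F)(U)$ lies in $\fa(U)$ if and only if it annihilates these elements. Thus $B$ embeds, as a $C$-module, into a finite sum of copies of $\del C$ and $\del \del C$. Now apply Lemmas~\ref{lem:finite} and~\ref{lem:delfinite}.

(b) Let $x$ be an even variable and fix $i$. The characteristic polynomial of the generic matrix $x$ in the $i$th tensor factor has an image in $C(\bk x)[t]$. Write this image as $t^{\nu} \pi_i(t)$ with $\pi_i(0) \ne 0$.

Let $U$ have variables $x,y,z$, and embed $C(U)$ in an algebraically closed field $K$. By \S \ref{ss:generic}, there is a representation $\rho \colon \rT(U) \to \Mat_n(K)$ with $\tr \rho(a)=\tau_i(a)$ for $a \in \rT_+(U)$. Write $\rho(x)=\xi_0 \oplus \xi_1$, with $\xi_0$ nilpotent of size $\nu$ and $\xi_1$ invertible. Let $e$ be the projector onto the first block. It is a polynomial in $\rho(x)$. We claim that
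\begin{equation} \label{eq:notrace}
\tr(e \rho(a))=0 \qquad \text{for all } a \in \rT_+(U).
\end{equation}

We may assume $\nu>0$. First let $a$ be even. For $s \in \bk$, the substitution $x \mapsto x+sa$ shows that $t^{\nu}$ divides the characteristic polynomial of $\rho(x)+s\rho(a)$. As $\bk$ is infinite, the same holds when $s$ is an indeterminate. Let $\alpha_0$ and $\alpha_1$ be the diagonal blocks of $\rho(a)$. Modulo $s^2$, this characteristic polynomial equals
\[
\det(t-\xi_0-s\alpha_0) \cdot \det(t-\xi_1-s\alpha_1).
\]
The second factor is a unit in $K[s,t]/(s^2,t^{\nu})$, so the first factor vanishes in this ring. Its coefficient of $t^{\nu-1}$ gives $\tr \alpha_0=0$, which is \eqref{eq:notrace}.

Now let $a$ be odd. For $j \ge 1$, the matrix $(e\rho(a))^{2j}$ is a $K$-linear combination of matrices $e\rho(a')$ with $a' \in \rT_+(U)$ even. So it has trace zero. Hence $e \rho(a)$ is nilpotent, and \eqref{eq:notrace} follows.

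By the Cayley--Hamilton theorem for $\xi_1$, we have $\pi_i(\rho(x))=e\,\pi_i(\rho(x))$. Regard $\pi_i(x)$ as an element of $(C \otimes F)(\bk x)$. For $w \in \{1,z\}$, \eqref{eq:notrace} gives
\[
\pi_i(x) \cdot \tau_i(wy) = \tr\big( e\, \pi_i(\rho(x))\, \rho(wy) \big) = 0.
\]
The elements $\pi_1(x), \ldots, \pi_d(x)$ commute, so their product lies in $\fa$ by the criterion in (a). Its constant term $\pi_1(0) \cdots \pi_d(0)$ is the required element of $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}

The ideals of $C_n^{\otimes d}$ satisfy the ascending chain condition by Lemma~\ref{lem:finite}, so we may use noetherian induction. Let $C$ be a non-zero quotient algebra of $C_n^{\otimes d}$. Call a finite $C$-module \defn{small} if a non-zero ideal of $C$ annihilates it. We assume that all small modules are stably noetherian, and must prove the same for all finite $C$-modules.

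Suppose that some $C(U)$ is not a domain. Choose a large $V$ containing $U$, and apply Lemma~\ref{lem:primes} to $C$. The resulting ideals are non-zero, because $C(V)$ is not a domain. So every finite module has a finite filtration with small quotients, and we are done. We now assume that every $C(U)$ is a domain, and let $B$ be as in \S \ref{ss:traces}.

\begin{lemma} \label{lem:marked}
Every $B$-module $Z$ that is finite over $C$ is stably noetherian over $F$.
\end{lemma}

\begin{proof}
Let $V$ be large for $B$. By Lemmas~\ref{lem:B}(a) and~\ref{lem:primes}, we may filter $Z$ and assume that it is a module over a quotient $B'$ of $B$ for which $B'(V)$ is a prime ring. If $C \to B'$ is not injective then $Z$ is small. So assume that it is injective.

Let $K$ be the fraction field of $C(V)$. Non-zero central elements of a prime ring are not zero divisors. Thus $B'(V)$ embeds in $B'(V) \otimes_{C(V)} K$, which is prime and finite dimensional, and hence simple. It follows that every non-zero ideal of $B'(V)$ meets $C(V)$ non-trivially. Since $V$ is large, we conclude:
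\begin{itemize}
\item[($*$)] A $B'$-module that is finite over $C$ and annihilated by a non-zero ideal of $B'$ is small.
\end{itemize}

Extending the center of this simple algebra to its algebraic closure $\overline{K}$, we obtain an embedding $B'(V) \subset \Mat_m(\overline{K})$ for some $m$, with $C(V)$ acting by scalars. The image of $\rT(V)$ spans $\Mat_m(\overline{K})$. The image of $\rT_+(V)$ therefore spans an ideal. This ideal is non-zero by Lemma~\ref{lem:B}(b), so it is all of $\Mat_m(\overline{K})$.

The ideal $I_m$ has zero image in $B'(V)$, and hence in $B'$. Thus $F \to B'$ factors through $R_m$. Put $\fc=\fc_m$. Its image in $B'$ is central, and is non-zero because $f_m$ is multilinear and does not vanish on $\Mat_m$. As $B'(V)$ is prime, $\fc^j B' \ne 0$ for all $j$.

Let $Z_0$ be the largest submodule of $Z$ annihilated by $\fc$. It is a $B'$-submodule. By ($*$), both $Z_0$ and $Z/\fc Z$ are small. It therefore suffices to treat
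\[
Z'=(\fc Z+Z_0)/Z_0.
\]
Using Lemma~\ref{lem:central}, we extend the action of $\fc$ on $Z'$ to an action of $C_m$ by
\[
t \cdot \sum_i c_i z_i = \sum_i (tc_i) z_i \qquad (t \in C_m(U),\ c_i \in \fc(U),\ z_i \in Z(U)).
\]
To see that this is well defined, suppose that $\sum_i c_iz_i \in Z_0(U)$. For a substitution $\phi$ from $U$ to $U'$ and $c \in \fc(U')$, we have
\[
c \cdot \phi\Big( \sum_i (tc_i) z_i \Big) = \big(c\,\phi(t)\big) \cdot \phi\Big( \sum_i c_i z_i \Big) = 0.
\]
Hence $\sum_i (tc_i)z_i \in Z_0(U)$, as required.

Each $Z'/\fc^j Z'$ is small by ($*$), and so it is stably noetherian. Proposition~\ref{prop:conductor}, with $D=C_m$, shows that $Z'$ is stably noetherian over $\bk \oplus \fc$. This is a subalgebra of $R_m$, and so $Z'$ is stably noetherian over $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $Y$ be a finite $C$-module. By Lemma~\ref{lem:finite}, there is a $g$ such that every $Y(U)$ is generated over $C(U)$ in degrees $\le g$. We use induction on $g$; if $g<0$ then $Y=0$.

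Let $Z \subset \del Y$ be the image of the multiplication map $\del C \otimes_C Y \to \del Y$. This map is $(C \otimes F)$-linear, with $F$ acting on the source through $\del C$. Thus $Z$ is a $B$-module. It is finite over $C$ by Lemmas~\ref{lem:finite} and~\ref{lem:delfinite}, so it is stably noetherian over $F$ by Lemma~\ref{lem:marked}.

Every element of $\del Y(U)$ is a sum of products $cv$, where $c$ belongs to $C$, $v$ belongs to $Y$ and has degree $\le g$, and the marker occurs in exactly one of the two factors. If it occurs in $c$ then $cv \in Z(U)$. If it occurs in $v$ then $v$ has degree $\le g-1$ as an element of $\del Y(U)$. So the finite $C$-module $\del Y/Z$ is generated in degrees $\le g-1$, and it is stably noetherian by induction.

It follows that $\del Y$ is stably noetherian over $F$, and hence over $E$. By Corollary~\ref{cor:key}, $Y$ is stably noetherian.
\end{proof}

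\subsection{Proof of Theorem~\ref{mainthm4}} \label{ss:hook}

We now compare the two choices of $\Gamma$. Let $N \subset F^{\otimes d}$ be a submodule for trivial $\Gamma$, and let $U$ be $\bZ/2$-graded. Let $u \in N(\bk^r)$ be multilinear and let $a_1, \ldots, a_r \in \rT_+(U)$ be homogeneous for parity. Substitute $a_i$ for $x_i$ in $u$, and multiply each monomial by the Koszul sign of the order in which the $a_i$ occur. Let $N^*(U) \subset \rT(U)^{\otimes d}$ be the span of all elements so obtained. Then $N^*$ is a submodule of $F^{\otimes d}$ for $\Gamma=\bZ/2$.

The module $N$ is closed under replacing a variable by a product of new variables. So we obtain the same span if we only allow $a_i \in U$. In other words, $N^*(U)$ is the value of the polynomial functor $N$ on the super vector space $U$. Such evaluation is exact and compatible with tensor products. Moreover, $\bS_{\lambda}(\bk^{h|h})$ is non-zero exactly when $\lambda_{h+1} \le h$ \cite{BR}.

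\begin{proof}[Proof of Theorem~\ref{mainthm4}]
Let $I \subset F$ be a non-zero ideal, for trivial $\Gamma$. By Theorem~\ref{thm:classical}(a) and the Littlewood--Richardson rule, there is an $h$ such that $\lambda_{h+1} \le h$ for all $\bS_{\lambda}$ occurring in $(F/I)^{\otimes d}$. Put $V=\bk^{h|h}$. A subquotient of $(F/I)^{\otimes d}$ that vanishes on the super vector space $V$ is zero.

Consider the finitely generated $\bZ/2$-graded algebra $G=\rT(V)/I^*(V)$. The even part of its augmentation ideal satisfies the multilinear identities in $I$, so the even part of $G$ is PI. By Theorem~\ref{thm:classical}(b) and (c), $G$ is a quotient of $R_n(V)$ for some $n$.

Let $N_1 \subset N_2 \subset \cdots$ be submodules of $F^{\otimes d}$ containing the kernel of $F^{\otimes d} \to (F/I)^{\otimes d}$. By Corollary~\ref{cor:generic}, the images of the $N_i^*$ in $R_n^{\otimes d}$ stabilize. Each $N_i^*(V)$ contains the kernel of $\rT(V)^{\otimes d} \to G^{\otimes d}$, and so it is determined by its image in $R_n(V)^{\otimes d}$. Thus the spaces $N_i^*(V)$ stabilize. By the choice of $V$, so do the $N_i$.
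\end{proof}

\section{The free algebra} \label{s:free}

In this final section, we pass from proper quotients of $F$ to $F$ itself, and prove the main theorems. The group $\Gamma$ is now trivial. We state the preliminary results for left $F$-modules; by symmetry, they also hold for right modules.

\subsection{Torsion}

Let $Q$ be an $F$-module. An element $q \in Q(U)$ is \defn{torsion} if $gzq=0$, where $g$ is a non-zero noncommutative polynomial in new variables and $z$ is one more new variable. Let $I_g$ be the ideal of $F$ generated by $gz$. It is spanned by the elements $a\psi(g)b$, where $\psi$ is a substitution and $b$ has no constant term. The new variables can be substituted independently of those of $U$. Hence $gzq=0$ if and only if $I_g$ annihilates the $F$-submodule generated by $q$.

We may replace $g$ by $g'g$ or $gg'$, so finitely many torsion elements admit a common $g$. Thus the torsion elements form an $F$-submodule. It is stable under any algebra whose action commutes with that of $F$. If $gzq$ is torsion then so is $q$. So the quotient of $Q$ by its torsion submodule is \defn{torsion-free}, meaning that it has no non-zero torsion elements.

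\begin{proposition} \label{prop:free}
If $Q$ is a torsion-free $F$-module then each $Q(U)$ is a free $\rT(U)$-module.
\end{proposition}

\begin{proof}
The module $Q(U)$ is non-negatively graded, and $\operatorname{Tor}_1^{\rT(U)}(\bk, Q(U))$ is the kernel of the multiplication map $U \otimes Q(U) \to Q(U)$. So it suffices to show that this map is injective. It is a map of polynomial functors, so we need only consider multilinear elements. Thus suppose that
\[
x_1q_1+\cdots+x_rq_r=0,
\]
where $q_i$ involves only the variables $x_j$ with $j \ne i$. By symmetry, it is enough to show that $q_r=0$.

Let $t$ be a new variable and let $s_i$ be the substitution $x_i \mapsto tx_i$. The operators $s_i$ commute with one another and with left multiplication by $t$. The operator $t-s_i$ annihilates $x_iq_i$. Applying $\prod_{i<r} (t-s_i)$ to our relation gives
\begin{equation} \label{eq:beidar}
\sum_{k=0}^{r-1} t^k x_r p_k = 0,
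\end{equation}
where no $p_k$ involves $x_r$, and $p_{r-1}=q_r$.

Let $z_1, \ldots, z_{r-1}$ be new variables, and consider the Capelli polynomial
\[
\kappa(u_1, \ldots, u_r) = \sum_{\omega \in \fS_r} \sgn(\omega)\, u_{\omega(1)} z_1 u_{\omega(2)} \cdots z_{r-1} u_{\omega(r)}.
\]
Put $\Lambda(u)=\kappa(1,t,\ldots,t^{r-2},u)$, and write $\Lambda(u)=\sum_j a_j u b_j$, where $a_j$ and $b_j$ are polynomials in $t$ and the $z_i$. Then $\Lambda(t^k)=0$ for $k \le r-2$. On the other hand, $g=\Lambda(t^{r-1})$ is a signed sum of distinct words, so it is non-zero.

In \eqref{eq:beidar}, substitute $x_r \mapsto b_jx_r$, multiply on the left by $a_j$, and sum over $j$. We obtain $gx_rq_r=0$. The element $q_r$ involves neither $x_r$ nor the variables of $g$. So it is torsion, and hence zero.
\end{proof}

\subsection{A basis theorem}

We now obtain analogs of Propositions~\ref{prop:hilbert} and~\ref{prop:conductor} for $F$.

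\begin{proposition} \label{prop:freebasis}
Let $Z$ be a module over an algebra $\cR$. Suppose that $(F/I) \otimes Z$ is noetherian over $\cR$ for every non-zero ideal $I$ of $F$. Let $X$ be an $(F \otimes \cR)$-submodule of $F \otimes Z$.
\begin{enumerate}
\item $X$ is finitely generated. Thus $F \otimes Z$ is noetherian over $F \otimes \cR$.
\item For every non-zero ideal $I$ there is a non-zero ideal $I'$ with $X \cap (I' \otimes Z) \subset IX$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X' \subset F \otimes Z$ be the inverse image of the torsion submodule of $(F \otimes Z)/X$. By Proposition~\ref{prop:free}, each $X'(U)$ is a direct summand of $\rT(U) \otimes Z(U)$ as a $\rT(U)$-module. Thus
\begin{equation} \label{eq:pure}
X' \cap (J \otimes Z)=JX' \qquad \text{for every ideal $J$ of $F$.}
\end{equation}
Taking $J=F_+$, we see that $X'/F_+X'$ embeds in $Z$, which is noetherian over $\cR$. By the graded Nakayama lemma, $X'$ is generated over $F \otimes \cR$ by finitely many elements $\xi_1, \ldots, \xi_s$.

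These elements are torsion modulo $X$, so there is a non-zero $g$ with $gz\xi_i \in X$ for all $i$. The elements $gz\xi_i$ generate $I_gX'$. Thus $I_gX'$ is finitely generated and contained in $X$. By \eqref{eq:pure}, $X/I_gX'$ embeds in $(F/I_g) \otimes Z$, so it is finitely generated too. This proves (a).

For (b), take $I'=II_g$. By \eqref{eq:pure}, we have $X \cap (I' \otimes Z) \subset II_gX' \subset IX$.
\end{proof}

\begin{corollary} \label{cor:bimodule}
Let $Z$ be a module such that $(F/I') \otimes (F/I'') \otimes Z$ is noetherian for all non-zero ideals $I'$ and $I''$.
\begin{enumerate}
\item The right $E$-module $E \otimes Z$ is noetherian over $E$.
\item Let $P \subset E \otimes Z$ be an $E$-submodule, let $I$ be a non-zero ideal of $F$, and let $J$ be the ideal $I \otimes F+F \otimes I$ of $E$. Then $P/PJ$ is a subquotient of $(F/I') \otimes (F/I'') \otimes Z$ for some non-zero $I'$ and $I''$.
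\end{enumerate}
\end{corollary}

\begin{proof}
Write $E \otimes Z=F \otimes F \otimes Z$. By Proposition~\ref{prop:freebasis}(a), each $(F/I') \otimes F \otimes Z$ with $I' \ne 0$ is noetherian over the second copy of $F$. We may therefore apply the proposition to the first copy of $F$, with the second copy in the role of $\cR$. This gives (a). It also gives a non-zero $I'$ such that the kernel of $P \to (F/I') \otimes F \otimes Z$ lies in $P(I \otimes F)$.

Let $P'$ be the image of this map. Proposition~\ref{prop:freebasis}(b), applied to the second copy of $F$, gives a non-zero $I''$ such that the kernel of $P' \to (F/I') \otimes (F/I'') \otimes Z$ lies in $P'(F \otimes I)$. The kernel of the composite map is then contained in $PJ$, which proves (b).
\end{proof}

\subsection{Proof of the main theorems}

We prove a statement that is better suited to induction.

\begin{theorem} \label{thm:mixed}
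Let $Y$ be a finite tensor product, possibly empty, of quotients of $F$ by non-zero ideals. Then $F^{\otimes r} \otimes Y$ is noetherian for all $r \ge 0$.
\end{theorem}

\begin{proof}
Let $I \subset F_+$ be a non-zero ideal contained in all the ideals that occur in $Y$. Then $Y$ is a quotient of a tensor power of $F/I$. So the case $r=0$ is Theorem~\ref{mainthm4}.

Let $r \ge 1$, and assume the result for smaller $r$ and all $Y$. Since $F=\bk \oplus F_+$, it suffices to treat $L \otimes Y$, where $L=F_+^{\otimes r}$. We apply Proposition~\ref{prop:key} with $\cR=\bk$. Substituting an element of $I$ for the marker kills the factor of $Y$ in which the marker occurs, so $\epsilon_Y(\del Y \otimes I)=0$.

We have $\del F_+=FyF \cong E$ as right $E$-modules. Thus, by \eqref{eq:leibniz},
\[
\del L \otimes Y \cong E \otimes Z, \qquad Z=\big( F_+^{\otimes (r-1)} \otimes Y \big)^{\oplus r}.
\]
By induction, $Z$ satisfies the hypothesis of Corollary~\ref{cor:bimodule}. Part (a) of that corollary is condition (a) of Proposition~\ref{prop:key}.

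For condition (b), let $P \subset E \otimes Z$ be an $E$-submodule. The ideal $J=I \otimes F+F \otimes I$ annihilates $F_+/I$. So $P \otimes_E (F_+/I)$ is a quotient of $(P/PJ) \otimes (F_+/I)$. By Corollary~\ref{cor:bimodule}(b), it is a subquotient of
\[
(F/I') \otimes (F/I'') \otimes Z \otimes (F/I)
\]
for some non-zero $I'$ and $I''$. This module has $r-1$ free factors, so it is noetherian by induction. Proposition~\ref{prop:key} now shows that $L \otimes Y$ is noetherian.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mainthm1}, \ref{mainthm2} and~\ref{mainthm3}]
Taking $Y=\bk$ in Theorem~\ref{thm:mixed}, we see that $F^{\otimes d}$ is noetherian. By \S \ref{ss:modules}, this is Theorem~\ref{mainthm2}.

For any operad, \cite[Theorem~3.1]{SST} identifies three categories: right modules over the operad (that is, modules over the opposite of its wiring category), polynomial functors on its finitely generated free algebras, and polynomial representations of the Lie algebra of derivations in infinitely many variables. The tensor powers of the free algebra generate these categories. For the non-unital associative operad the generators are the modules $F_+^{\otimes d}$. For the unital one they are the functors $F^{\otimes d}$, with all algebra homomorphisms acting, so their subobjects are in particular submodules in our sense. In both cases the generators are noetherian, and the category is locally noetherian. Modules over a quotient operad form a full subcategory closed under subobjects. This proves Theorem~\ref{mainthm3}, and also Theorem~\ref{mainthm1} for $n=\infty$.

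Finally, let $n$ be finite. By \cite[\S 4.4]{SST}, the category of polynomial representations of $\fh_n$ is the quotient of that of $\fh_{\infty}$ by a localizing subcategory. It is therefore locally noetherian, which proves Theorem~\ref{mainthm1}.
\end{proof}

\end{document}
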